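# Functionals of covariance matrices are as hard to estimate as functionals of Gaussian means

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimax rates for functionals of large covariance matrices have so far been derived one functional and one parameter class at a time, usually by adapting arguments from the Gaussian sequence model. We show that the two models always have the same sample complexity, up to a subpolynomial factor. Take any dimension $p$, any class of covariance matrices with spectrum in a fixed compact subset of $(0,\infty)$, and any bounded functional. Every quadratic risk function attainable in one model at sample size $n$ is attainable in the other at sample size $n(np)^{o(1)}$, up to an error smaller than any power of $1/(np)$. No relation between $n$ and $p$ is needed, although the models are far apart in the sense of Le Cam when $p\gg n$. For sparse matrices, in the range where they are consistently estimable in Frobenius norm, the factor $(np)^{o(1)}$ is replaced by an explicit constant, which is $1+o(1)$ near the identity.

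## 1. Introduction

Functionals of a covariance matrix $\Sigma$ calibrate high-dimensional tests [Bai and Saranadasa (1996)] and measure the strength and sparsity of dependence. Fan, Rigollet and Wang (2015) began the minimax study of such functionals for sparse matrices. They treated the sum of squared correlations, a row-wise $\ell_r$ functional and a detection problem, each in a range of the parameters.

A much larger theory is available for Gaussian means. It covers quadratic functionals [Cai and Low (2005), Collier, Comminges and Tsybakov (2017)], nonsmooth functionals [Lepski, Nemirovski and Spokoiny (1999), Cai and Low (2011), Collier, Comminges and Tsybakov (2020)] and testing [Ingster and Suslina (2003)]. Fan, Rigollet and Wang present their work as an extension of part of that theory, and identify the dependence among sample covariances as an obstacle. Where both models have been analyzed, the answers tend to agree; see, for example, Cai and Wu (2020). We ask whether they must.

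The known general links between the models transform the data of one into the data of the other. A normalized Wishart matrix is close in total variation to a Gaussian matrix exactly when $p^3=o(n)$ [Jiang and Li (2015), Bubeck, Ding, Eldan and Rácz (2016)]. Le Cam equivalence is known for smooth stationary and locally stationary covariance structures [Golubev, Nussbaum and Zhou (2010), Butucea, Meister and Rohde (2024)]. For a sparse rank-one spike, there are reductions in parts of the range $n\ge p$ [Brennan and Bresler (2019), Bresler and Harbuzova (2025)]. We will see that no general equivalence of this kind exists when $p\gg n$.

We show that the models nevertheless have the same quadratic risks in every dimension, up to a subpolynomial change of the sample size (Theorem 3.1). This holds for all bounded functionals and all classes of well-conditioned matrices, sparse or not. It transfers upper bounds, lower bounds and adaptivity in both directions. For sparse classes we give a second comparison with explicit constants (Theorem 4.1 and Corollary 4.1), which also transfers logarithmic factors.

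Our notion of comparison is an approximate form of the "less noisy" order of Körner and Marton (1977), in the $\chi^2$ formulation of Makur and Polyanskiy (2018). Polynomial estimators are easy to transfer, but Bayes estimators are in general far from polynomials of low degree. We therefore split an arbitrary prior into pieces that satisfy a strong data processing inequality [Ahlswede and Gács (1976), Anantharam, Gohari, Kamath and Nair (2013)]. On such pieces, polynomials are optimal. Decompositions of measures into concentrated pieces appear in Austin (2018) and Eldan (2020). Here two further facts are needed: the decomposition can be generated from data, and a piece that is good for one model is also good for the other.

Section 2 gives two examples. Section 3 states the main theorem and derives it from three lemmas, which are proved in the appendices. Section 4 treats sparse matrices.

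*Notation.* We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean (Frobenius) norm and inner product of vectors, matrices and tensors, and $\|\cdot\|_{\rm op}$ for the operator norm. For a random $T$, $\|T\|_q=(\mathbb E|T|^q)^{1/q}$, $\|T\|=\|T\|_2$ and $\operatorname{var}T=\|T-\mathbb ET\|^2$. The set of symmetric $p\times p$ matrices with spectrum in $[a,b]$ is $\mathcal S(a,b)$. The matrix $G$ is standard Gaussian in the Euclidean space of symmetric matrices. We denote the $j$th derivative tensor of $\psi$ by $D^j\psi$, mutual information by $I(\cdot\,;\cdot)$, and $\|F-\mathbb E[F\mid Z]\|^2$ by $\operatorname{mmse}(F\mid Z)$. The values of the positive constants $c,C$ vary between occurrences.

## 2. Two motivating examples

We compare the *covariance model* and the *sequence model*,
$$
\mathsf X(n):\ X_1,\dots,X_n\ \text{i.i.d. }\mathcal N(0,\Sigma),\qquad\qquad \mathsf Y(n):\ Y=\Sigma+\sqrt{2/n}\,G .
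$$
In $\mathsf Y(n)$, where $n$ need not be an integer, each entry above the diagonal is observed with independent $\mathcal N(0,1/n)$ noise.

### 2.1. Measuring the amount of correlation

Consider $L_r(\Sigma)=\sum_{i<j}|\sigma_{ij}|^r$ on the class
$$
\mathcal F_q(R)=\Big\{\Sigma\succeq0:\ \operatorname{diag}(\Sigma)=I,\ \sum_{i\ne j}|\sigma_{ij}|^q\le R\Big\},\qquad 0\le q<2,
$$
of Fan, Rigollet and Wang (2015), who studied $r=2$. For $r\le1$, the sharp lower bounds in the sequence model compare two mixtures with matching moments, and use the fact that the mixtures factor over the entries. In $\mathsf X(n)$ they do not factor. Corollary 4.2 obtains the rates without any computation with mixtures.

### 2.2. Testing structural hypotheses

Suppose that we test $\Sigma\in\Theta_0$ against $\Sigma\in\Theta_1$, where $\Theta_0$ describes sparsity, a factor structure or a clustering of the variables. The usual $\chi^2$ method gives lower bounds for a simple null, but there is no comparable recipe for composite ones. Testing is, however, estimation of the functional that equals $-1$ on $\Theta_0$ and $1$ on $\Theta_1$. A comparison valid for all bounded functionals therefore covers all such problems.

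## 3. Equivalence in arbitrary dimension

We first show that the sequence model cannot simulate even one observation of the covariance model unless its sample size is at least of order $p$.

**Proposition 3.1.** *Let $p\to\infty$ through even values. Let $\Sigma=I+A$, where $A$ is uniformly distributed among the symmetric matrices with eigenvalues $\pm1/2$ of equal multiplicity. Say that a unit vector $v$ succeeds if $v^\top Av>1/8$. In $\mathsf X(1)$, the vector $X_1/|X_1|$ succeeds with probability tending to one. In $\mathsf Y(N)$ with $N=o(p)$, every rule succeeds with probability tending to zero.*

*Proof.* We have $X_1^\top AX_1/p\to1/4$ and $|X_1|^2/p\to1$ in probability, which proves the first claim.

In $\mathsf Y(N)$, the posterior has density proportional to $\exp(N\langle A,Y-I\rangle/2)$ with respect to the prior. With probability tending to one, $\|Y-I\|_{\rm op}\le C\sqrt{p/N}$. Conjugation by a reflection preserves the prior, and changes $A$ by a matrix of rank at most two and norm at most one. Hence, for any unit vectors $v,v'$,
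$$
\mathbb P(v\text{ succeeds}\mid Y)\le e^{C\sqrt{Np}}\,\mathbb P(v'\text{ succeeds}\mid Y).
$$
Averaged over a uniform $v'$, the right side is at most $e^{C\sqrt{Np}-cp}$, by concentration on the sphere. ∎

We therefore compare the models through estimation problems.

**Definition 3.1.** Write $\mathsf E\succeq_\eta\mathsf E'$ on $\Theta$ if the following holds. For every map $F$ from $\Theta$ to the unit ball of a Euclidean space and every estimator $\hat F'$ in $\mathsf E'$, there is an estimator $\hat F$ in $\mathsf E$ such that
$$
\mathbb E_\Sigma|\hat F-F(\Sigma)|^2\le \mathbb E_\Sigma|\hat F'-F(\Sigma)|^2+\eta\qquad\text{for all }\Sigma\in\Theta .
$$

This relation passes to subsets of $\Theta$.

**Theorem 3.1.** *Fix $0<a\le b$, $\varepsilon\in(0,1)$ and $D>0$. There is a constant $P_0$ such that, whenever $np\ge P_0$ and $N\ge(np)^\varepsilon n$,*
$$
\mathsf X(N)\succeq_\eta\mathsf Y(n)\quad\text{and}\quad \mathsf Y(N)\succeq_\eta\mathsf X(n)\qquad\text{on }\mathcal S(a,b),\qquad\eta=(np)^{-D}.
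$$

We comment on the statement before proving it.

1. The constant $P_0$ depends on neither the functional nor the class. Thus the minimax risks satisfy $\mathcal R_{\mathsf X}(N)\le\mathcal R_{\mathsf Y}(n)+\eta$ and $\mathcal R_{\mathsf Y}(N)\le\mathcal R_{\mathsf X}(n)+\eta$ for all of them at once. When $p$ is polynomial in $n$, all exponents of sample complexity agree, and so do the elbows between regimes. Functionals bounded by a power of $np$ are covered by rescaling.

2. The comparison is pointwise in $\Sigma$, so adaptive estimators transfer. Since $F$ may be matrix valued, it also covers the estimation of $\Sigma$, $\Sigma^{-1}$ or spectral projectors in Frobenius norm.

3. Suppose that two subsets of $\mathcal S(a,b)$ can be tested with error probabilities at most $\delta$ in one model at size $n$. Then they can be tested with error probabilities at most $4\delta+\eta$ in the other at size $N$: use the sign of $\hat F$ for the functional of Section 2.2.

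4. The sequence model is invariant under all Euclidean isometries. Applying the theorem twice shows that, to this precision, the difficulty of a covariance problem depends only on the Euclidean geometry of $(\Theta,F)$. It is unchanged if $I+A$ is replaced by $I-A$, or if the entries above the diagonal are rearranged by any fixed permutation, as long as the matrices remain in $\mathcal S(a,b)$.

5. The proof does not give efficient algorithms. We do not know whether $(np)^\varepsilon$ can be replaced by a constant on all of $\mathcal S(a,b)$ when $\log p=o(n)$.

**Conventions for the proof.** Put $P=np$, which is assumed large. Use the parameter $A=\Sigma/a-I$, so that $0\preceq A\preceq(b/a)I$. For a *size* $m$ and a *strength* $\lambda>0$, define
$$
\mathsf X(m,\lambda):\ m\text{ i.i.d. rows }\mathcal N(0,I+\lambda A),\qquad\qquad \mathsf Y(m,\lambda):\ \sqrt{m\lambda}\,A+G .
$$
Then $\mathsf X(n)$ is equivalent to $\mathsf X(n,1)$, and $\mathsf Y(n)$ to $\mathsf Y(a^2n/2,1)$. The letters $\mathsf E,\mathsf E'$ stand for $\mathsf X,\mathsf Y$ in either order, and also for observations from these models.

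All sizes are at most $P^2$, and all strengths are bounded by a constant. Constants depend only on $a,b,\varepsilon,D$ and on numbers chosen in terms of these. We use three properties common to both models.

- Given $A$, the observation is Gaussian with covariance between $I$ and $CI$.
- The Ornstein–Uhlenbeck kernel $z\mapsto\mathcal N(\sqrt\theta z,(1-\theta)I)$ multiplies the strength by $\theta$.
- $I(A;\mathsf E(m,\lambda))\le Cmp\lambda$.

Priors have finite support. A *label* is a finite-valued random variable distributed jointly with $A$. Unless stated otherwise, observations are *fresh*: given $A$, they are independent of each other and of all labels.

**Definition 3.2.** A prior is *$\gamma$-flat* for an experiment $\mathsf E$ if $I(U;\mathsf E)\le\gamma I(U;A)$ for every label $U$. It is *flat* if this holds with $\gamma=1/2$.

The quantity
$$
I(U;\mathsf E)-\gamma I(U;A)\tag{3.1}
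$$
is a continuous function of the prior minus the average of the same function over the posteriors given $U$. By Carathéodory's theorem, its maximum over labels is attained. The maximum is nonnegative. By the chain rule, *all posteriors given a maximizer are $\gamma$-flat*, since otherwise refining the label would increase (3.1).

The first lemma says that flatness can be achieved using data, together with a label that carries almost no information.

**Lemma 3.1.** *Let $\beta\in(0,1/2]$ and let $m,r$ be positive integers. For every prior there are labels $S,U$ such that:*

- *$S$ is a randomized function of an observation from $\mathsf E(\lceil Cr^3m/\beta\rceil,1)$;*
- *$I(U;A\mid S)\le C2^{-r}mp/\beta$;*
- *every posterior given $(S,U)$ is $\beta$-flat for $\mathsf E(m,1/2)$.*

In the next two lemmas, $\alpha,B>0$ are fixed, $L=\lceil P^{4\alpha}\rceil$, and $\nu\ge L$ is an integer.

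**Lemma 3.2.** *If the prior is flat for $\mathsf E'(L^2\nu,2)$ and $|F|\le1$, then*
$$
\operatorname{mmse}(F\mid\mathsf E(L\nu,1))\le\operatorname{mmse}(F\mid\mathsf E'(\nu,1))+P^{-B}.
$$

Lemma 3.1 gives flatness for $\mathsf E$, whereas Lemma 3.2 needs it for $\mathsf E'$. The third lemma connects the two.

**Lemma 3.3.** *Fix $\lambda\ge1$. Suppose that the prior is flat for $\mathsf E(L^2\nu,1/2)$, and that every posterior given the label $U$ is flat for $\mathsf E'(L^2\nu,2\lambda)$. Then*
$$
I(U;\mathsf E'(\nu,\lambda))\le I(U;\mathsf E(L\nu,1/4))+P^{-B}.
$$

*Proof of Theorem 3.1.* **Reduction to Bayes risks.** It suffices to prove, for every finitely supported prior, that
$$
\operatorname{mmse}(F\mid\mathsf E(N))\le\operatorname{mmse}(F\mid\mathsf E'(n))+\eta.\tag{3.2}
$$
Indeed, the estimators with values in the unit ball form a weak-$*$ compact convex subset of $L^\infty$, on which each risk is convex and lower semicontinuous. By the minimax theorem, (3.2) gives the required $\hat F$ on every finite set of parameters. Compactness then gives it on $\mathcal S(a,b)$.

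Choose
$$
B=2D+2,\qquad\beta=P^{-\varepsilon/4},\qquad J=\Big\lceil\frac{4(B+3)}\varepsilon\Big\rceil,\qquad\alpha=\frac{\varepsilon}{16(2J+3)} .
$$
Put $\nu=Ln$ and $m=L^{2J+2}\nu$, so that $m\le CP^{\varepsilon/4}n$.

**Transfer of flatness.** Consider a prior that is $\beta$-flat for $\mathsf E(m,1/2)$. For $1\le j\le J+1$, let $\mathsf E'_j=\mathsf E'(L^{2j}\nu,2^j)$ and $\gamma_j=1/(j+1)$. Let $U_j$ maximize (3.1) for $(\mathsf E'_j,\gamma_j)$. Take these labels independent given $A$, and put $R_j=I(U_j;A)$.

For $j\le J$, Lemma 3.3 and $\beta$-flatness give
$$
I(U_{j+1};\mathsf E'_j)\le I(U_{j+1};\mathsf E(L^{2j+1}\nu,1/4))+P^{-B}\le\beta R_{j+1}+P^{-B}.
$$
The posteriors given $U_{j+1}$ are $\gamma_{j+1}$-flat for $\mathsf E'_{j+1}$, hence for $\mathsf E'_j$. Also $I(U_j;A\mid U_{j+1})\le R_j$. Therefore
$$
\gamma_jR_j\le I(U_j;\mathsf E'_j)\le I(U_{j+1};\mathsf E'_j)+I(U_j;\mathsf E'_j\mid U_{j+1})\le\beta R_{j+1}+P^{-B}+\gamma_{j+1}R_j .
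$$
Thus $R_j\le C(\beta R_{j+1}+P^{-B})$. Since $R_{J+1}\le CI(A;\mathsf E'_{J+1})\le CP^2$, iteration gives $R_1\le CP^{-B}$. The posteriors given $U_1$ are flat for $\mathsf E'(L^2\nu,2)$.

**Conclusion.** Given an arbitrary prior, apply Lemma 3.1 with $r=\lceil(B+4)\log_2P\rceil$. Apply the preceding step to each posterior given $(S,U)$, and put $V=(U,U_1)$. Then $I(V;A\mid S)\le CP^{-B}$, and Lemma 3.2 applies to each posterior given $(S,V)$.

By Pinsker's inequality, replacing $V$ with a draw from its law given $S$ changes the law of $(A,S,V)$ by at most $CP^{-B/2}$ in total variation. Hence
$$
\begin{aligned}
\operatorname{mmse}(F\mid S,\mathsf E(L\nu,1))&\le\operatorname{mmse}(F\mid S,V,\mathsf E(L\nu,1))+CP^{-B/2}\\
&\le\operatorname{mmse}(F\mid S,V,\mathsf E'(\nu,1))+CP^{-B/2}\\
&\le\operatorname{mmse}(F\mid\mathsf E'(n))+P^{-D}.
\end{aligned}
$$
The pair $(S,\mathsf E(L\nu,1))$ can be generated from $\mathsf E(N)$, because $C(r^3m/\beta+L\nu)\le P^\varepsilon n$. This proves (3.2). ∎

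## 4. Explicit constants for sparse covariance matrices

On a set of small Frobenius diameter, no decomposition of the prior is needed. Sparsity allows a pilot estimator to reduce the problem to such a set.

**Theorem 4.1.** *Fix $0<a\le b$ and $\varepsilon\in(0,1)$. There is $c>0$ such that, for $n\ge1/c$, any $p$, and any $\Theta\subset\mathcal S(a,b)$ of Frobenius diameter at most $c$,*
$$
\mathsf Y\big((1+\varepsilon)n/a^2\big)\ \succeq_\eta\ \mathsf X(n)\ \succeq_\eta\ \mathsf Y\big((1-\varepsilon)n/b^2\big)\tag{4.1}
$$
*on $\Theta$, with $\eta=e^{-cn}$.*

**Corollary 4.1.** *Fix also $q\in[0,2)$ and $D>0$. There is $c>0$ such that, if $p\ge2$ and $(R\vee1)(\log(np)/n)^{1-q/2}\le c$, then (4.1) holds on $\mathcal F_q(R)\cap\mathcal S(a,b)$ with $\eta=(np)^{-D}$.*

Let $d=p(p-1)/2$. Let $\Theta_s$ consist of the correlation matrices in $\mathcal S(1/2,2)$ with at most $s$ nonzero entries above the diagonal.

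**Corollary 4.2.** *Fix $0<r\le1$. There is $c>0$ such that, for $1\le s\le d$ and $s\log(np)\le cn$, in the covariance model,*
$$
\inf_{\hat L}\sup_{\Sigma\in\Theta_s}\mathbb E_\Sigma\big(\hat L-L_r(\Sigma)\big)^2\asymp\frac{s^2}{n^r}\times
\begin{cases}\log^{r}(1+d/s^2),&s\le\sqrt d,\\ \log^{-r}(1+s^2/d),&s>\sqrt d.\end{cases}
$$

The proofs use variance bounds of the type of Hoeffding (1948) and Bhattacharyya (1946). Write $(x)_j=x(x+1)\cdots(x+j-1)$.

**Lemma 4.1.** *Let $\Sigma\in\mathcal S(a,b)$. All derivatives are taken at $\Sigma$.*

*(i) In $\mathsf Y(t)$, every polynomial in $\Sigma$ has an unbiased polynomial estimator. A bounded or polynomial statistic with mean $\psi$ has variance $\sum_{j\ge1}|D^j\psi|^2/(j!\,(t/2)^j)$.*

*(ii) In $\mathsf X(n)$, every polynomial $\psi$ of degree at most $k<n$ has an unbiased estimator with variance at most $\sum_{j\ge1}\big(\frac{2b^2}{n-k}\big)^j|D^j\psi|^2/j!$.*

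*(iii) In $\mathsf X(n)$, a bounded statistic with mean $\psi$ has variance at least $\sum_{j\ge1}a^{2j}|D^j\psi|^2/(j!\,(n/2)_j)$.*

*Proof.* Part (i) is the Hermite expansion.

For (ii), use the U-statistic in the matrices $X_lX_l^\top$ whose kernel is the symmetric multi-affine form of $\psi$. Its $j$th Hoeffding component is the average, over distinct indices, of
$$
D^j\psi[X_{l_1}X_{l_1}^\top-\Sigma,\dots,X_{l_j}X_{l_j}^\top-\Sigma]/j!.
$$
The covariance operator of $X_1X_1^\top$ has norm at most $2b^2$. This component therefore has variance at most $(2b^2)^j|D^j\psi|^2/(j!^2\binom nj)$, and the components are orthogonal.

For (iii), whitening reduces the claim to $\Sigma=I$ and $a=1$. Let $T$ be the statistic, which we may take to be scalar. Let $f=\mathbb E\nabla^{2j}T$, defined by integration by parts. This is a symmetric tensor over $\mathbb R^n\otimes\mathbb R^p$, and the chaos of order $2j$ contributes $|f|^2/(2j)!$ to $\operatorname{var}T$. The heat equation gives
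$$
\langle D^j\psi,H\rangle=2^{-j}\langle f,\operatorname{Sym}(I_n^{\otimes j}\otimes H)\rangle .
$$
For each permutation $\pi$ of the $2j$ indices, $\langle I_n^{\otimes j},\pi I_n^{\otimes j}\rangle\ge0$ and $\langle H,\pi H\rangle\le|H|^2$. Hence
$$
|\operatorname{Sym}(I_n^{\otimes j}\otimes H)|^2\le|H|^2|\operatorname{Sym}I_n^{\otimes j}|^2=|H|^2\,\frac{2^j(n/2)_j}{(2j-1)!!},
$$
where the equality is Wick's formula for the $j$th moment of $\chi^2_n$. Thus $|D^j\psi|^2\le j!\,(n/2)_j|f|^2/(2j)!$. Summing over $j$ proves (iii). ∎

*Proof of Theorem 4.1.* Let $T$ be the given estimator. We may assume that $|T|\le1$. Let $\psi$ be its mean, and put $\delta=\varepsilon/20$ and $k=\lfloor\delta n\rfloor$.

In either comparison, Lemma 4.1 gives numbers $u\le Cn$ and $v\ge(1+\varepsilon/2)u$ with two properties. First,
$$
\sum_{j\ge1}\frac{|D^j\psi(\Sigma)|^2}{j!\,w_j}\le\operatorname{var}_\Sigma T\le1,\qquad w_j=u^j\prod_{i=0}^{j-1}(1+2i/n).\tag{4.2}
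$$
Second, in the other model every polynomial $\phi$ of degree at most $k$ has an unbiased estimator with variance at most $\sum_{j=1}^k|D^j\phi|^2/(j!\,v^j)$. For $j\le k$ we have $w_j/v^j\le(1+\delta)^{-2j}$.

Take $\phi$ to be the Taylor polynomial of $\psi$ of degree $k$ at a point of $\Theta$. Let $c_0$ bound the diameter of $\Theta$. Since $\psi$ is analytic, (4.2) at that point gives, for $0\le j\le k$ and $\Sigma\in\Theta$,
$$
\frac{|D^j(\psi-\phi)(\Sigma)|}{\sqrt{j!\,v^j}}\le\sum_{i>k-j}\left[\binom{i+j}{j}\frac{w_{i+j}}{v^j}\,\frac{c_0^{2i}}{i!}\right]^{1/2}.
$$
We use the bounds
$$
\binom{i+j}j\le(1+\delta)^j(1+1/\delta)^i,\qquad \frac{w_{i+j}}{w_j}\le C^i(n)_i,\qquad \frac{(n)_i}{i!}z^i\le(1-z)^{-n}\quad(0\le z<1).
$$
For small $c_0$, they show that the bracket is at most $(1+\delta)^{-i-j}e^{Cc_0^2n}$. The sum is then at most $Ce^{-c'n}$.

By the triangle inequality and (4.2), the root risk of the unbiased estimator of $\phi$ is at most
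$$
\big(|\psi(\Sigma)-F(\Sigma)|^2+\operatorname{var}_\Sigma T\big)^{1/2}+C(k+1)e^{-c'n}.
$$
Squaring and taking $c$ small completes the proof. ∎

*Proof of Corollary 4.1.* By compactness, as in Section 3, we may take the parameter set finite. Spend a small fixed fraction of the sample size on a pilot estimator $\hat\Sigma$. With probability at least $1-(np)^{-D}/8$, all its entries have error at most $\tau=C\sqrt{\log(np)/n}$.

Any two members of $\mathcal F_q(R)$ that are entrywise within $\tau$ of $\hat\Sigma$ are at squared Frobenius distance at most $CR\tau^{2-q}$. Apply Theorem 4.1, with $\varepsilon/2$, to this set and the remaining data. The estimator can be taken in the unit ball, so its loss is at most $4$ when the pilot fails. ∎

*Proof of Corollary 4.2.* Collier, Comminges and Tsybakov (2020) show that the displayed expression is the minimax rate for $\sum_i|\theta_i|^r$ over $s$-sparse $\theta\in\mathbb R^d$ observed with $\mathcal N(0,I/n)$ noise. Their lower bounds use only vectors with $\max_i|\theta_i|\le C\sqrt{\log(1+d)/n}$. The corresponding correlation matrices lie in $\Theta_s$ when $c$ is small.

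The same rate therefore holds on $\Theta_s$ in $\mathsf Y(t)$ for $t\asymp n$. Apply Corollary 4.1 to $L_r/s$ with $q=0$, $R=2s$ and $D=3$. The error $s^2(np)^{-3}$ is of smaller order than the rate. ∎

## Appendix A. Proof of Lemma 3.1

**Step 1: any label can be imitated from data.** Let $U^*$ be a label with $I(U^*;A)=R$, and let $1/2\le t<t+h\le1$. Let $Z=(Z_1,\dots,Z_M)$ be fresh observations from $\mathsf E(m,t+h)$. Using only $Z$, draw $U$ from the conditional law of $U^*$ given $Z$. We claim that
$$
I(U;A)\le R,\qquad I(U;\mathsf E(m,t+h))\ge I(U^*;\mathsf E(m,t))-\frac{CR}{Mh}.\tag{A.1}
$$

The pairs $(U,Z)$ and $(U^*,Z)$ have the same law. Thus
$$
I(U;A)+I(U;Z\mid A)=I(U;Z)=I(U^*;Z)\le R .
$$
This proves the first inequality. Since the $Z_l$ are independent given $A$, symmetry also gives $I(U;Z_1\mid A)\le R/M$.

Talagrand's (1996) inequality states that $W_2^2(\mu,\mathcal N(z,\Gamma))\le2\|\Gamma\|_{\rm op}\operatorname{KL}(\mu,\mathcal N(z,\Gamma))$. Applied given $(A,U)$, it couples $Z_1$ with a fresh observation $Z'$ from $\mathsf E(m,t+h)$ so that $\|Z_1-Z'\|^2\le CR/M$.

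Let $Q$ be the Ornstein–Uhlenbeck kernel with $\theta=t/(t+h)$. Let $f_u$ be the log-likelihood ratio of the law of $\mathsf E(m,t)$ given $U^*=u$ to its marginal law. The variational formula for relative entropy gives the log-Harnack inequality [cf. Wang (2010)]
$$
Qf_u(z)\le\log Qe^{f_u}(z')+\frac t{2h}|z-z'|^2 .
$$
Evaluate this at $(u,z,z')=(U,Z_1,Z')$ and take expectations. The left side becomes $I(U^*;\mathsf E(m,t))$. Since $\mathbb E\,Qe^{f_u}(Z')=1$ for each fixed $u$, the same variational formula bounds the first term on the right by $I(U;Z')$. This proves (A.1). By averaging, (A.1) also holds conditionally on a label $S$.

**Step 2: halving.** We use logarithmically many rounds of fresh data, each of which halves a potential, somewhat as in Park and Pham (2024). For $t\in[1/2,1]$, put
$$
\Phi_S(t)=\max_U\big\{I(U;\mathsf E(m,t)\mid S)-\beta(\tfrac32-t)\,I(U;A\mid S)\big\}.
$$
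This is nondecreasing in $t$ and lies between $0$ and $Cmp$. Evaluating a maximizer $U^*$ for level $t$ at level $t+h$ shows that
$$
I(U^*;A\mid S)\le\Phi_S(t+h)/(\beta h).\tag{A.2}
$$

Let $h=1/(16r)$ and $t_0\in[3/4,1]$. Some $t\in\{t_0-h,\dots,t_0-4h\}$ satisfies $\Phi_S(t+h)-\Phi_S(t)\le\Phi_S(t_0)/4$. Apply Step 1 to a maximizer at this $t$, with $M=\lceil C/(\beta h^2)\rceil$ and $C$ large. By (A.1) and (A.2), the resulting label $U$ has value at least $\Phi_S(t)-\Phi_S(t_0)/4$ at level $t+h$. The chain rule gives
$$
\Phi_{(S,U)}(t_0-4h)\le\Phi_{(S,U)}(t+h)\le\Phi_S(t+h)-\Phi_S(t)+\tfrac14\Phi_S(t_0)\le\tfrac12\Phi_S(t_0).
$$

Start with a constant $S$ and $t_0=1$, and repeat this $r$ times with fresh data. The total size used is $rMm\le Cr^3m/\beta$, and the final label $S$ satisfies $\Phi_S(3/4)\le C2^{-r}mp$. Now let $U$ be a maximizer for $\Phi_S(1/2)$. Its posteriors are $\beta$-flat, and (A.2) with $h=1/4$ bounds $I(U;A\mid S)$. ∎

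## Appendix B. Polynomials under a flat prior and proof of Lemma 3.2

Let $\xi=(X,Y)$ consist of fresh observations from $\mathsf X(n_1,\lambda_1)$ and $\mathsf Y(n_2,\lambda_2)$. Either part may be absent. Let $\mathcal P_k$ denote the polynomials in $\xi$ of degree at most $k$, with values in a Euclidean space. Let $\Pi_k$ be the orthogonal projection onto $\mathcal P_k$ under the joint law of $(A,\xi)$.

Put $\rho=P^{-\alpha}$. In this appendix and the next, constants may depend on degrees and on orders of moments, but never on dimensions or on the prior.

**Lemma B.1.** *Suppose that the prior is flat for $\mathsf E(m,\lambda)$, where $\lambda\ge1/2$ and $m\ge L(n_1\vee n_2)$. Let $h(A,\xi)$ be affine in $\xi$.*

*(i) For $f\in\mathcal P_k$ and $q<\infty$, $\|f\|_q+\|\nabla f\|_q\le C\|f\|$.*

*(ii) Let $\Lambda(A)$ be a symmetric operator on the space of values, with $I\preceq\Lambda\preceq CI$. Let $g_k\in\mathcal P_k$ solve $\mathbb E\langle\Lambda g_k-h,f\rangle=0$ for all $f\in\mathcal P_k$. Then, for every fixed $K$,*
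$$
|\mathbb E\langle\Lambda g_k-h,f\rangle|\le C\rho^k\|h\|\,\|f\|\qquad\text{for all }f\in\mathcal P_K .
$$

*(iii) If $\xi$ consists only of an observation of type $\mathsf E$, of strength at most $\lambda/2$, then $\|\mathbb E[h\mid\xi]-\Pi_kh\|\le C\rho^k\|h\|$.*

Parts (i) and (ii) hold whichever model the prior is flat for.

*Proof.* For a square integrable $T(\xi)$, let $e_i(A)=\mathbb E[\nabla^iT\mid A]$, defined by integration by parts. Let $T_{(i)}$ be the Wiener chaos component of order $i$ of $T$ given $A$. The conditional covariance of $\xi$ lies between $I$ and $CI$, so $\|T_{(i)}\|\asymp\|e_i\|$. Put $\bar n=n_1\vee n_2$.

**Step 1: a Poincaré inequality.** Apply flatness to a label with $\mathbb P(U=\pm1\mid A)=(1\pm t\phi(A))/2$, and let $t\to0$. This shows that the squared maximal correlation between $A$ and $\mathsf E(m,\lambda)$ is at most $1/2$. Hence every statistic $W$ of $\mathsf E(m,\lambda)$ satisfies
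$$
\operatorname{var}\mathbb E[W\mid A]\le\mathbb E\operatorname{var}(W\mid A).\tag{B.1}
$$
We claim that, for every fixed $i$ and $K$,
$$
\|e_i-\mathbb Ee_i\|\le C\sum_{l=1}^K\rho^l\|e_{i+l}\|+C\rho^K\|T\|\tag{B.2}
$$
in two cases:

- (a) $T\in\mathcal P_K$, in which case the last term can be omitted;
- (b) $T$ is arbitrary and $\xi$ is as in (iii).

In case (a), $e_i$ is a polynomial in $A$. Let $\nabla_l$ be the gradient in row $l$ of $X$. By the heat equation, differentiating a conditional mean in $A$ amounts to applying $\frac{\lambda_1}2\sum_l\nabla_l\otimes\nabla_l+\sqrt{n_2\lambda_2}\,\nabla_Y$ under the expectation. By Cauchy–Schwarz,
$$
|D^je_i|\le C\bar n^{j/2}\sum_{l=j}^{2j}|e_{i+l}|.\tag{B.3}
$$
By Lemma 4.1(i) or (ii), $e_i$ has an unbiased estimator in $\mathsf E(m,\lambda)$ with variance at most $C\sum_{j\ge1}m^{-j}|D^je_i|^2$. Since $\bar n/m\le\rho^4$, (B.1) gives the claim.

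In case (b), write $\xi=\sqrt\theta\,\xi^0+\sqrt{1-\theta}\,\zeta$. Here $\xi^0$ has strength $\lambda$, $\zeta$ is standard Gaussian and $\theta\le1/2$. Put $T^0(\xi^0)=\mathbb E[\nabla^iT\mid\xi^0]$. Then $\|T^0\|\le C\|T\|$ and $\mathbb E[\nabla^lT^0\mid A]=\theta^{l/2}e_{i+l}$.

Generate $\xi^0$ from an observation $Z$ of $\mathsf E(m,\lambda)$. For type $\mathsf X$, multiply $Z$ by $\bar n$ rows of a Haar orthogonal matrix. For type $\mathsf Y$, apply the Ornstein–Uhlenbeck kernel with parameter $\bar n/m$. The statistic $W=\mathbb E[T^0\mid Z]$ is unbiased for $e_i$. Its variance given $A$ is the covariance between the values of $T^0$ at two copies of $\xi^0$ generated independently from the same $Z$.

Given $A$ and the Haar matrices, these copies are jointly Gaussian. Their largest canonical correlation $\tau\le1$ is $\bar n/m$ for type $\mathsf Y$. For type $\mathsf X$, it is the norm of an $\bar n\times\bar n$ corner of a Haar matrix. The standard bounds on singular values of Gaussian matrices give $\mathbb E\tau^l\le C(\bar n/m)^{l/2}\le C\rho^{2l}$. By Mehler's formula,
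$$
\mathbb E\operatorname{var}(W\mid A)\le\sum_{l\ge1}\mathbb E\tau^{l\wedge K}\,\|T^0_{(l)}\|^2 ,
$$
and (B.1) gives the claim.

**Step 2: proof of (i).** For polynomials of bounded degree, the chaos expansion gives $\|\nabla f\|\le C\|f\|$. Case (a) with $i=0$ and the Gaussian Poincaré inequality give $\operatorname{var}f\le C\|\nabla f\|^2$. Apply the latter to $|f|^q$ with $q$ even. Hölder's inequality then yields $\|f\|_{2q}\le C(\|f\|_q+\|\nabla f\|_{2q})$. Induction on the degree and on $q$ proves (i).

**Step 3: proof of (ii) and (iii).** We iterate the Poincaré inequality, as is done in higher order concentration [Bobkov, Götze and Sambale (2019)]. If $\mathbb E\nabla^iT=0$ for all $i<j$, then downward induction in (B.2) gives, in either case,
$$
\|T_{(i)}\|\le C\rho^{j-i}\|T\|,\qquad i\le j.\tag{B.4}
$$

For (ii), we may assume $K>k$, and we let $g=g_K$. For (iii), let $g=\mathbb E[h\mid\xi]$ and $\Lambda=I$. Put $r_0=g$. For $j\ge1$, let $r_j$ be $g$ minus the polynomial of degree less than $j$ for which $\mathbb E\nabla^ir_j=0$ for all $i<j$. This polynomial is found by solving a triangular system. Then
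$$
g=r_j+\sum_{i<j}(r_i-r_{i+1}),\qquad r_i-r_{i+1}\in\mathcal P_i,\qquad \mathbb E\langle\Lambda g-h,r_j\rangle=0 .
$$
Given $A$, the function $h$ has degree at most one, and $\Lambda(r_i-r_{i+1})$ has degree at most $i$. Applying (B.4) to $r_j$ gives
$$
\|r_j\|\le C\rho^{j-1}\|h\|+C\sum_{i<j}\rho^{j-i}\big(\|r_i\|+\|r_{i+1}\|\big).
$$
The term $C\rho\|r_j\|$ on the right can be absorbed. Starting from $\|r_0\|\le\|h\|$, induction gives $\|r_j\|\le C\rho^{j-1}\|h\|$.

Taking $j=k+1$ shows that $g$ is within $C\rho^k\|h\|$ of $\mathcal P_k$. This proves (iii). It also proves (ii), because $g_k$ is the projection of $g_K$ onto $\mathcal P_k$ for the equivalent inner product defined by $\Lambda$. ∎

*Proof of Lemma 3.2.* Let $T=\Pi_kF$ in $\mathsf E'(\nu,1)$. For a large constant $k$, Lemma B.1(iii) shows that its Bayes risk is within $P^{-B}$ of the minimum. Its mean $\psi(A)$ is a polynomial, and (B.3) gives $|D^j\psi|^2\le C\nu^j\operatorname{var}(T\mid A)$ for $j\ge1$.

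By Lemma 4.1, $\psi$ has an unbiased estimator in $\mathsf E(L\nu,1)$ with variance at most $CL^{-1}\operatorname{var}(T\mid A)$. As an estimator of $F$, it has the same bias as $T$ and no larger variance. ∎

## Appendix C. Proof of Lemma 3.3

We observe both models at once and trade one strength for the other. The prior is not known to be flat for $\mathsf E'$, so we have no control of its posterior means. We use their polynomial projections instead. These are the low-degree estimators of Schramm and Wein (2022) and, for the score, the score matching estimators of Hyvärinen (2005).

Let $\xi=(\xi_1,\xi_2)=(X,Y)$ be as in Appendix B. The part of type $\mathsf E'$ has size $\nu$ and strength in $[\lambda_0,\lambda]$. The part of type $\mathsf E$ has size $L\nu$ and strength in $[\lambda_0,1/4]$. Here $\lambda_0=P^{-B-4}$. Parts (i) and (ii) of Lemma B.1 apply to the prior and to every posterior given $U$.

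Let $\Gamma=I+\lambda_1A$. The gradient in $\xi$ of the log-density given $A$ is
$$
\mathbf s=(\mathbf s_1,\mathbf s_2)=\big(-X\Gamma^{-1},\ \sqrt{n_2\lambda_2}\,A-Y\big).
$$
It is affine in $\xi$, and $\mathbb E[\operatorname{div}f\mid A]=-\mathbb E[\langle\mathbf s,f\rangle\mid A]$ for polynomial $f$. Put
$$
g=\Pi_k\mathbf s,\qquad\tilde\Gamma=\Pi_k\Gamma .
$$
A superscript $U$ denotes the same construction under the posterior given $U$. Put $\Delta=\Pi_k^UA-\Pi_kA$.

We will choose a large even integer $q$, and then a much larger $k$. A quantity is *negligible* if these choices make its $L^2$ norm smaller than any prescribed power of $1/P$, uniformly in the strengths. We write $\approx$ for equality up to a negligible quantity.

By Lemma B.1(i) and Hölder's inequality, products of the projections above and of their derivatives have each fixed $L^t$ norm at most $CP^c$. The exponent $c$ depends on the number of factors but not on $k$. Lemma B.1(ii) therefore lets us *exchange $\mathbf s$ and $g$, or $\Gamma$ and $\tilde\Gamma$, in an expectation against such a product*, with negligible error, provided the product does not depend on $U$. If it does depend on $U$, the same holds with $g^U$ and $\tilde\Gamma^U$.

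**Step 1: a substitute for mutual information.** Define
$$
M_i=\|\mathbf s_i-g_i\|^2,\qquad\omega=\tfrac12\big(M_1\,d\log\lambda_1+M_2\,d\log\lambda_2\big).
$$
By de Bruijn's identity, replacing $g$ with $\mathbb E[\mathbf s\mid\xi]$ would turn $\omega$ into the differential of $I(A;\xi)$.

Consider the two edges that start at $(\lambda_0,\lambda_0)$. The edge $e$ raises the strength of $\mathsf E$ to $1/4$, and the edge $e'$ raises that of $\mathsf E'$ to $\lambda$. Abbreviate $\mathsf E=\mathsf E(L\nu,1/4)$ and $\mathsf E'=\mathsf E'(\nu,\lambda)$.

Projections have larger error than conditional means, and $I(A;\xi)\le CP^{-B-1}$ at the starting point. So, for every prior,
$$
\int_e\omega\ge I(A;\mathsf E)-CP^{-B-1},\qquad\int_{e'}\omega\ge I(A;\mathsf E')-CP^{-B-1}.
$$
Conversely, $M_i$ can only increase if the other part of $\xi$ is discarded. Lemma B.1(iii) then shows that, up to negligible errors, $\int_e\omega\le I(A;\mathsf E)$ and $\mathbb E\int_{e'}\omega^U\le I(A;\mathsf E'\mid U)$.

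Put $\bar\omega=\omega-\mathbb E\omega^U$. Since $I(U;\cdot)=I(A;\cdot)-I(A;\cdot\mid U)$ for fresh observations,
$$
I(U;\mathsf E')\le\int_{e'}\bar\omega+CP^{-B-1},\qquad\int_e\bar\omega\le I(U;\mathsf E)+CP^{-B-1}.\tag{C.1}
$$
By Pythagoras' theorem, with $w=g_1^U-g_1$,
$$
\bar\omega=\frac{\|w\|^2}{4\lambda_1^2}\,d(\lambda_1^2)+\frac{n_2\|\Delta\|^2}2\,d\lambda_2.\tag{C.2}
$$

**Step 2: the forms are nearly closed.** We have
$$
M_1=\|\mathbf s_1\|^2+\min_{f\in\mathcal P_k}\mathbb E\big[2\operatorname{div}_{\xi_1}f+|f|^2\big].
$$
The first term does not depend on $\lambda_2$. The minimizer $g_1$ is smooth in the strengths, because the Gram matrix of $\mathcal P_k$ is positive definite.

For a fixed polynomial $\phi$, we have $\lambda_2\partial_{\lambda_2}\mathbb E\phi=-\frac12\mathbb E\mathcal L\phi$, where $\mathcal L$ is the Ornstein–Uhlenbeck generator in $\xi_2$. Moreover,
$$
\mathcal L\big[2\operatorname{div}_{\xi_1}g_1+|g_1|^2\big]=2\operatorname{div}_{\xi_1}\mathcal Lg_1+2\langle g_1,\mathcal Lg_1\rangle+2|\nabla_{\xi_2}g_1|^2 .
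$$
The first two terms cancel in expectation, since $\mathcal Lg_1\in\mathcal P_k$. By the envelope theorem, and the same argument for $M_2$,
$$
\lambda_2\partial_{\lambda_2}M_1=-\|\nabla_{\xi_2}g_1\|^2,\qquad\lambda_1\partial_{\lambda_1}M_2=-\|\nabla_{\xi_1}g_2\|^2 .
$$

It remains to show that $\nabla g$ is nearly symmetric. Let $x,y$ index the scalar coordinates of $\xi$, and put $H_{xy}=\partial_xg_y-\partial_yg_x$. Integration by parts gives
$$
\tfrac12\|H\|^2=\mathbb E\sum_{x,y}H_{xy}\,\partial_xg_y=-\mathbb E\sum_{x,y}\mathbf s_xH_{xy}g_y-\mathbb E\sum_{x,y}(\partial_xH_{xy})\,g_y .
$$
In the first sum, exchange $\mathbf s_x$ for $g_x$. The result vanishes by antisymmetry. In the second, exchange $g_y$ for $\mathbf s_y$ and integrate by parts. The result vanishes because $\sum\partial_x\partial_yH_{xy}=0$. Thus $H\approx0$.

It follows that $d\omega$ is negligible, and the same holds for each $d\omega^U$. Let $\ell$ be the path from the end of $e'$ to the end of $e$ that is straight in the coordinates $(\lambda_1^2,\lambda_2)$. Green's theorem gives
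$$
\int_e\bar\omega\approx\int_{e'}\bar\omega+\int_\ell\bar\omega.\tag{C.3}
$$

**Step 3: a Stein identity.** From now on, a subscript $l$ refers to row $l$ of $X$, and $\mathbf s_l,g_l,w_l\in\mathbb R^p$ are the corresponding rows. The posterior mean of $\Gamma$ is a Stein kernel for $X_l$, in the sense of Ledoux, Nourdin and Peccati (2015). We show that $\tilde\Gamma$ approximately satisfies the corresponding equation.

For a polynomial vector field $f$ of the kind described above,
$$
\mathbb E\langle X_l,f\rangle=\mathbb E\langle\Gamma,\nabla_lf\rangle\approx\mathbb E\langle\tilde\Gamma,\nabla_lf\rangle=-\mathbb E\langle\tilde\Gamma\mathbf s_l+\operatorname{div}_l\tilde\Gamma,f\rangle\approx-\mathbb E\langle\tilde\Gamma g_l+\operatorname{div}_l\tilde\Gamma,f\rangle .
$$
Taking $f=X_l+\tilde\Gamma g_l+\operatorname{div}_l\tilde\Gamma$ shows that this polynomial is negligible. The same holds with superscripts $U$. Subtracting the two relations gives
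$$
\tilde\Gamma w_l\approx-\lambda_1v_l,\qquad\text{where }v_l=\Delta\,g_l^U+\operatorname{div}_l\Delta.\tag{C.4}
$$

**Step 4: $\tilde\Gamma$ is well conditioned.** We have
$$
\mathbb E\operatorname{tr}\tilde\Gamma^q\approx\mathbb E\operatorname{tr}\Gamma\tilde\Gamma^{q-1}\le Cp^{1/q}(\mathbb E\operatorname{tr}\tilde\Gamma^q)^{1-1/q},
$$
so $\mathbb E\operatorname{tr}\tilde\Gamma^q\le Cp$.

Next, apply Lemma B.1(ii) with $h=I$ and with $\Lambda$ equal to left multiplication by $\Gamma$. This gives a matrix $R\in\mathcal P_k$ with $\|R\|\le\sqrt p$ and
$$
\mathbb E\langle\tilde\Gamma R-I,f\rangle\approx\mathbb E\langle\Gamma R-I,f\rangle\approx0 .
$$
Taking $f=\tilde\Gamma R-I$ yields $\tilde\Gamma R\approx I$. Then $R^\top\approx R^\top\tilde\Gamma R$, which is symmetric, so we may replace $R$ by its symmetric part. In particular, $R\tilde\Gamma\approx I$. Since $\Gamma\succeq I$,
$$
\mathbb E\operatorname{tr}R^q\le\mathbb E\operatorname{tr}\Gamma R^q\approx\mathbb E\operatorname{tr}\tilde\Gamma R^q\approx\mathbb E\operatorname{tr}R^{q-1},
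$$
and hence $\mathbb E\operatorname{tr}R^q\le Cp$.

By Markov's inequality, $\|\tilde\Gamma\|_{\rm op}\vee\|R\|_{\rm op}\le P^\alpha$ outside an event of probability at most $CP^{1-\alpha q}$. For large $q$, Hölder's inequality shows that this event contributes negligibly to $\|\tilde\Gamma w_l\|$ and $\|Rv_l\|$. Therefore (C.4) gives, up to negligible errors,
$$
\|w\|\le P^\alpha\lambda_1\|v\|,\qquad\lambda_1\|v\|\le P^\alpha\|w\|.\tag{C.5}
$$

**Step 5: the size of $v$.** Let $f=(f_l)$ be a polynomial of bounded degree whose coefficients may depend on $U$, with $\|f\|\le CP^c$. Apply Lemma B.1(i) and (ii) under each posterior, and integrate by parts:
$$
\mathbb E\langle v,f\rangle\approx\mathbb E\sum_l\langle\Delta\,\mathbf s_l+\operatorname{div}_l\Delta,f_l\rangle=-\mathbb E\Big\langle\Delta,\sum_l\nabla_lf_l\Big\rangle.\tag{C.6}
$$
Take $f=v$. Since $\|\sum_l\nabla_lv_l\|\le\sqrt{n_1}\|\nabla v\|\le C\sqrt{n_1}\|v\|$, we get $\|v\|\le C\sqrt{n_1}\|\Delta\|$ up to a negligible error.

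For the reverse bound, note that $\Delta$ is symmetric in the rows of $X$, and that each of its monomials involves at most $k$ rows. For fixed $(U,Y)$, it is therefore a U-statistic of order $k$. Let $\Delta^{(l)}$ be the same U-statistic computed without row $l$. Then $\sum_l\Delta^{(l)}=n_1\Delta$. The Hoeffding decomposition given $(A,U,Y)$ gives
$$
\|\Delta^{(l)}\|^2\le\frac{n_1}{n_1-k}\|\Delta\|^2\le2\|\Delta\|^2 .
$$
Take $f_l=-\Delta^{(l)}X_l$ in (C.6). Then $\sum_l\nabla_lf_l=-n_1\Delta$. Also $\|f\|^2\le Cn_1\|\Delta\|^2$, because $X_l$ and $\Delta^{(l)}$ are independent given $A$. Hence $\sqrt{n_1}\|\Delta\|\le C\|v\|$ up to a negligible error.

**Step 6: conclusion.** By Step 5 and (C.5), up to negligible errors,
$$
cP^{-2\alpha}\,n_1\|\Delta\|^2\le\frac{\|w\|^2}{\lambda_1^2}\le CP^{2\alpha}\,n_1\|\Delta\|^2 .
$$
So each coefficient in (C.2) equals $\|\Delta\|^2$ times the size of its model, within a factor $CP^{2\alpha}$ for $\mathsf X$ and a constant factor for $\mathsf Y$.

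Along $\ell$, the coordinate of $\mathsf E$ increases by at least $1/20$, and that of $\mathsf E'$ decreases by at most $C$. The size of $\mathsf E$ is $L\ge P^{4\alpha}$ times that of $\mathsf E'$. The positive term in (C.2) therefore dominates at every point of $\ell$, and $\int_\ell\bar\omega\ge0$ up to a negligible error. Together with (C.1) and (C.3), this gives $I(U;\mathsf E')\le I(U;\mathsf E)+P^{-B}$. ∎
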